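\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Xo}{\hat X^\circ}
\newcommand{\gd}{\operatorname{gd}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}

\begin{document}

\title{Perverse Sheaves with Small Euler Characteristic\\ on Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Weissauer [We] proved that an irreducible perverse sheaf with Euler characteristic zero on a complex abelian variety is invariant under a nonzero abelian subvariety. Another proof is due to Schnell [S]. We show that the same conclusion holds whenever the Euler characteristic is small compared with the abelian variety generated by the support (theorem \ref{main}). For simple abelian varieties of dimension $g$ we find the optimal threshold, which is $2g-2$ (theorem \ref{simple}).

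\bigskip
The theorem of [We] has been carried over to finite fields [W2] and to semiabelian varieties [LMW], always for Euler characteristic zero. In the quantitative direction, Kr\"amer and Weissauer [KrW] showed that an irreducible perverse sheaf with Euler characteristic one is a skyscraper sheaf. For smooth subvarieties with ample normal bundle, the absolute value of the topological Euler characteristic is at least $g$ by [JKLM, section 2]. The inequalities of Pareschi--Popa [PP] and Lazarsfeld--Popa [LP] concern holomorphic Euler characteristics and Hodge numbers of irregular varieties. The bounds below allow arbitrary singularities and monodromy, and they do not require the abelian variety to be general.

\section{Formulation of the main results}

{\it Notations}. Let $X$ be a complex abelian variety, $V=Lie(X)$ and $S=V^*$, so that $T^*X=X\times S$. Subvarieties are closed and irreducible. For a subvariety $Z$ let $\langle Z\rangle$ be the smallest abelian subvariety which has a coset containing $Z$. We call $Z$ {\it degenerate} if its connected stabilizer $Stab(Z)^0$ is nonzero. Quotients $f:X\to B$ have connected kernel, and simple factors are taken up to isogeny.

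Perverse sheaves have complex coefficients, and $\chi(K)=\sum_i(-1)^i\dim H^i(X,K)$. We say that $K$ is {\it translation invariant} if there is an abelian subvariety $A\neq 0$ with $T_x^*K\cong K$ for all $x\in A$. A character $\psi$ in $\Char(X)=Hom(\pi_1(X),\C^*)$ defines a local system $L_\psi$ and a twist $K_\psi=K\otimes L_\psi$. The intermediate extension of a local system $L$ is written $IC(L)$.

\begin{Theorem}\label{main}
Let $K$ be an irreducible perverse sheaf with support $Z$ on a complex abelian variety. Let $g=\dim\langle Z\rangle$, let $b$ be the largest dimension of a simple factor of $\langle Z\rangle$, and let $e$ be the number of elliptic curves among the simple factors of $Stab(Z)^0$, counted with multiplicity. If
$$ \chi(K)\ <\ \max\{\,1,\ 2b-2,\ g-e\,\}\ ,$$
then $K$ is translation invariant.
\end{Theorem}

If $Z$ is a point we put $b=0$. The entry $1$ in the maximum is the theorem of [We], which we use in the proof. Notice that $e=0$ if $Z$ is nondegenerate, or if $X$ has no elliptic factor. The main part of the work is the following case.

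\begin{Theorem}\label{simple}
Let $X$ be a simple complex abelian variety of dimension $g$. An irreducible perverse sheaf $K$ on $X$ with $\chi(K)<2g-2$ is a skyscraper sheaf or is isomorphic to $L_\psi[g]$ for some character $\psi$.
\end{Theorem}

{\it Sharpness}. A very general curve $C$ of genus $g\geq 2$ has simple Jacobian, and the perverse sheaf $\C_C[1]$ on the Jacobian has Euler characteristic $2g-2$. So theorem \ref{simple} is optimal for every $g\geq 2$.

The hypothesis that $X$ is simple cannot be omitted. A product of $k$ curves of genus two, inside the product of their Jacobians, gives $g=2k$ and $\chi=2^k$. This is less than $2g-2$ for $k=2,3$. For $k=1,2$ it equals $g$, so the bound $g-e$ of theorem \ref{main} is attained in these cases. We do not determine the optimal bound for non-simple $X$. In particular we do not know whether the term $e$ is needed.

\begin{Corollary}
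Let $X$ be simple of dimension $g$. The intersection complex of a subvariety $Z$ with $0<\dim Z<g$ has Euler characteristic at least $2g-2$. If $Z$ is smooth, then $|\chi_{top}(Z)|\geq 2g-2$. Every irreducible representation of the Tannaka group [KrW] of a semisimple perverse sheaf on $X$ has dimension one or at least $2g-2$.
\end{Corollary}

For the last assertion recall that these representations correspond to irreducible perverse sheaves $K$ with $\chi(K)>0$, and have dimension $\chi(K)$.

\medskip
{\it Outline of the proof}. In section \ref{gauss} we bound degrees of Gauss maps from below, using a theorem of Voisin on rational equivalence. Together with the results on direct images in section \ref{direct}, this reduces theorem \ref{main} to theorem \ref{simple}. It also shows that a counterexample to theorem \ref{simple} has a very restricted characteristic cycle.

In section \ref{hodge} we deform a counterexample to a Hodge module. As in Popa--Schnell [PS], we then apply the Fourier--Mukai transform to the graded pieces of its de Rham complex (section \ref{fourier}). This gives vector bundles $E_p$ on the dual abelian variety minus a finite set, and their ranks add up to $\chi(K)$. If the support has codimension at least two, Chern classes give enough lower bounds for these ranks (section \ref{codim}). Otherwise many $E_p$ could be line bundles. In section \ref{div} a Cayley--Bacharach argument for matrices shows that these line bundles are definite or numerically trivial. A Kodaira--Spencer argument then produces $g-2$ pieces of rank at least two and two further nonzero pieces.

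\section{Gauss degrees}\label{gauss}

For a subvariety $Z\subseteq X$ let $\Lambda_Z\subseteq X\times S$ be its conormal variety. Let $\gd(Z)$ be the degree of the projection $\Lambda_Z\to S$, with the value zero if the projection is not dominant. By [W1], $\gd(Z)=0$ holds if and only if $Z$ is degenerate. For a perverse sheaf $K$ with characteristic cycle $CC(K)=\sum m_Z\Lambda_Z$ all $m_Z$ are nonnegative, and by Franecki--Kapranov [FK]
\begin{equation}\label{index}
\chi(K)\ =\ \sum_Z m_Z\cdot\gd(Z)\ .
\end{equation}

We view $\xi\in S$ as a one-form, and call its zeros on $Z_{reg}$ the {\it critical points} of $\xi$. A general $\xi$ has exactly $\gd(Z)$ critical points. They are Morse points, and they avoid any given proper closed subset of $Z$. For arbitrary $\xi$ the number of isolated critical points, counted with Milnor numbers, is at most $\gd(Z)$.

We use the following theorem of Voisin [V, theorem 0.4(i)]: {\it a family of mutually rationally equivalent effective zero-cycles of degree $n$ on an abelian variety has dimension at most $n-1$.}

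\begin{Proposition}\label{gd}
Every nondegenerate subvariety $Z$ satisfies $\gd(Z)\geq\dim\langle Z\rangle$.
\end{Proposition}

{\it Proof}. We may assume $X=\langle Z\rangle$ and $d=\dim Z>0$. Then $g=\dim X\geq 2$. We use induction on $g$.

\medskip
Step 1) Suppose that there is a quotient $f:X\to B$ with
\begin{equation}\label{fib}
f(Z)\neq B\quad\mbox{ and }\quad \dim f(Z)<\dim Z\ .
\end{equation}
After dividing $B$ by $Stab(f(Z))^0$, the image $f(Z)$ is nondegenerate. It is not a point, since it generates $B\neq 0$. Let $A$ be the smallest abelian subvariety whose Lie algebra contains the kernel of $df\vert_{T_zZ}$ for general $z\in Z$. Then $0\neq A\subseteq Kern(f)$.

The image $Z'$ of $Z$ in $X/A$ is generically finite over $f(Z)$. Hence it is nondegenerate and of positive dimension. There are only countably many abelian subvarieties of $X$. So each component $F$ of a very general fiber of $Z\to Z'$ satisfies $\langle F\rangle=A$, and $F$ is nondegenerate because $Z$ is. In particular $a=\dim A$ and $a'=\dim X/A$ are at least $2$. By induction $\gd(F)\geq a$ and $\gd(Z')\geq a'$.

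\medskip
Step 2) Choose a very general one-form $\xi_0$ on $X/A$, and then a general $\eta\in S$. The form $\xi_0$ has at least $a'$ Morse points on $Z'$. On the fiber over each of them, $\eta$ has at least $a$ Morse points at which $Z\to Z'$ is a smooth morphism of smooth varieties.

Near such a point choose coordinates $(y,u)$ on $Z$, where $y$ is a system of coordinates on $Z'$. Write $\xi_0=d\varphi(y)$ and $\eta=d\rho(y,u)$. For $t\neq 0$ the critical points of $\xi_0+t\eta$ are the solutions of
$$\partial_y\varphi+t\,\partial_y\rho=0\ ,\qquad \partial_u\rho=0\ .$$
At $t=0$ the Jacobian of this system is invertible at our point. So for small $t\neq0$ there are at least $aa'$ isolated critical points, and $\gd(Z)\geq aa'\geq a+a'=g$.

\medskip
Step 3) Now suppose that no quotient satisfies (\ref{fib}), and put $n=\gd(Z)$. Sending $\xi$ to its critical points $z_1,\dots,z_n$ defines a rational map $\sigma$ from $S$ to $\Sym^nX$. The cycles in its image are rationally equivalent, so the image has dimension at most $n-1$. At a general $\xi$ the kernel of $d\sigma$ is the intersection $W$ of the conormal spaces of $Z$ at the points $z_i$. It therefore suffices to show $\dim W\leq 1$.

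Assume $\dim W\geq 2$, and take $\xi$ very general. The $z_i$ are critical points of every element of $W$. The Hessian determinant at $z_i$ is a homogeneous polynomial $\Delta_i$ of degree $d$ on $W$, with $\Delta_i(\xi)\neq 0$. Choose $\xi_0\in W\setminus\{0\}$ with $\Delta_1(\xi_0)=0$.

If $z_1$ were an isolated critical point of $\xi_0$, its Milnor number would be at least two. A general element of $W$ close to $\xi_0$ would then have the Morse points $z_1,\dots,z_n$, and one further isolated critical point close to $z_1$. This is impossible.

Hence $\xi_0$ vanishes on a curve $C\subseteq Z$ through $z_1$, and therefore on $\langle C\rangle$. For $f:X\to X/\langle C\rangle$ the differential $df\vert_{T_{z_1}Z}$ is neither injective nor surjective. Since $z_1$ is a very general point of $Z$, this $f$ satisfies (\ref{fib}), contrary to our assumption. \qed

\begin{Lemma}\label{comp}
Let $X$ be simple of dimension $g\geq 2$. Let $K$ be irreducible, and neither a skyscraper sheaf nor translation invariant. Then $CC(K)$ has a component $\Lambda_Y$ with $0<\dim Y<g$, and $\chi(K)\geq g$. If $\chi(K)<2g$, then $Y$ is unique and has multiplicity one. In that case either $K=IC(L)$ has support $Y$ and $L$ has rank one, or $Y$ is a divisor and $K=IC(L)$ for a local system $L$ on $X\setminus Y$.
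\end{Lemma}

{\it Proof}. If the support of $K$ is not $X$, take it for $Y$. Its multiplicity is the generic rank of $K$. Otherwise $K=IC(L)$ for a local system on a dense open subset of $X$. This $L$ does not extend to $X$, since irreducible local systems on $X$ are of the form $L_\psi$. So it has nontrivial monodromy around some divisor $Y$, and the conormal variety of every such divisor occurs in $CC(K)$.

Every subvariety $Y$ with $0<\dim Y<g$ is nondegenerate and generates $X$. So the remaining assertions follow from (\ref{index}) and proposition \ref{gd}. \qed

\section{Direct images}\label{direct}

We recall four known facts.

\begin{enumerate}
\item For a perverse sheaf $K$, the locus $\cS^i(K)$ of all $\psi$ with $H^i(X,K_\psi)\neq0$ is a finite union of translates of subgroups $\Char(X/C)$, where the $C$ are abelian subvarieties. For $i\neq 0$ it is a proper subset of $\Char(X)$ ([KrW], [S, section 7]).
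\item For a quotient $f:X\to B$ and general $\psi$, the complex $Rf_*(K_\psi)$ is perverse [KrW]. If $K$ is semisimple, so is this direct image [Mo2].
\item Let $q:X\to X/C$ and $c=\dim C>0$. Then ${}^pH^{-i}(Rq_*K)=0$ for $i>c$. Moreover ${}^pH^{-c}(Rq_*K)\neq 0$ holds if and only if $K$ has a nonzero perverse subsheaf of the form $q^*P[c]$ ([BBD, 4.2]).
\item An irreducible $K$ has $\chi(K)=0$ if and only if it is translation invariant. In this case $K$ is a twist of $q^*P[c]$, for some $q$ as in 3 and some irreducible $P$ with $\chi(P)>0$ ([We, theorems 1 and 2], [S, theorem 7.6]).
\end{enumerate}

\begin{Lemma}\label{push}
Let $K$ be irreducible with support $Z$, and not translation invariant. Let $f:X\to B$ be a quotient. For general $\psi$ the semisimple perverse sheaf $K_B=Rf_*(K_\psi)$ has Euler characteristic $\chi(K)$ and support $f(Z)$. None of its constituents is translation invariant.
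\end{Lemma}

{\it Proof}. The first assertion holds because twists do not change $\chi$.

\medskip
Step 1) Let $i\geq1$, and let $\psi_0\cdot\Char(X/C)$ be a component of $\cS^{-i}(K)$. Let $q:X\to X/C$. For general $\varphi\in\Char(X/C)$ we have
$$0\ \neq\ H^{-i}(X,K_{\psi_0\varphi})\ =\ H^0\bigl(X/C,\ {}^pH^{-i}(Rq_*K_{\psi_0})_\varphi\bigr)$$
by fact 1. So fact 3 gives $\dim C>i$. Thus $\cS^{-i}(K)$ has codimension at least $2i+2$. The same then holds for its intersection with a general coset $\psi\cdot\Char(B)$, taken inside this coset.

If $K_B$ had a translation invariant summand, then by fact 4 some $\cS^{-c}(K_B)$ with $c\geq1$ would contain a coset of codimension $2c$ in $\Char(B)$. This contradicts the estimate just obtained.

\medskip
Step 2) For the support we adapt the proof of [We, proposition 2]. Let $k=\dim f(Z)$, and let $y$ be a general point of $f(Z)$. Then $K_y=K\vert_{f^{-1}(y)}[-k]$ is a nonzero perverse sheaf, and the stalk of $K_B$ at $y$ has Euler characteristic $\pm\chi(K_y)$.

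Suppose $\chi(K_y)=0$, and apply fact 4 to an irreducible subobject of $K_y$. We obtain an abelian subvariety $C\subseteq Kern(f)$ of dimension $c>0$ and a character $\varphi\in\Char(X)$ with ${}^pH^{-c}(Rq_*(K_y)_\varphi)\neq0$, where $q:X\to X/C$. The fiber over $y$ is locally cut out by $k$ equations in $q(Z)$. So restriction to it, shifted by $[-k]$, is left $t$-exact. Hence ${}^pH^{-c}(Rq_*K_\varphi)\neq0$, and $K$ is translation invariant by fact 3. This contradiction shows that $y$ lies in the support of $K_B$. \qed

\begin{Lemma}\label{cc}
In the situation of lemma \ref{push}, let $\Lambda_Y$ be a component of $CC(K_B)$ with $Y$ nondegenerate. Then $Y\subseteq f(W)$ for some nondegenerate $W$ such that $\Lambda_W$ occurs in $CC(K)$.
\end{Lemma}

{\it Proof}. Characteristic cycles correspond to constructible functions, by taking stalkwise Euler characteristics. Under this correspondence $\Lambda_W$ becomes the Euler obstruction $\pm Eu_W$, and $Rf_*$ becomes integration over the fibers. The function $f_*Eu_W$ is a linear combination of functions $Eu_Y$ with $Y\subseteq f(W)$.

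Suppose that $W$ is stable under an abelian subvariety $C\neq0$. If $f(C)=0$, then $f_*Eu_W=0$ because $\chi_{top}(C)=0$. Otherwise $f_*Eu_W$ is invariant under $f(C)\neq0$, so only degenerate $Y$ occur in it. \qed

\section{Reduction to Hodge modules}\label{hodge}

In sections \ref{hodge} to \ref{div} the abelian variety $X$ is simple of dimension $g\geq3$. We call an irreducible perverse sheaf {\it small} if it is neither a skyscraper sheaf nor translation invariant, and has Euler characteristic $<2g-2$. We need three results on local systems on a smooth, connected, locally closed subset $U\subseteq X$.

\medskip
(A) {\it Absolute sets}. The local systems of given rank on $U$ with a given value of $\chi(IC(L))$ form an absolute $\overline\Q$-constructible set (Budur--Wang [BW]). This means that the set is $\overline\Q$-constructible, and remains so when the corresponding regular connections are conjugated by an automorphism of $\C$. The irreducible members form such a set as well.

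In rank one, every absolute $\overline\Q$-constructible set is a Boolean combination of torsion translates of subtori [BW, section 1.3]. So it contains a local system of finite order unless it is empty. In any rank, the members with quasi-unipotent local monodromy are Zariski dense in it (Bakker--Brunebarbe--Tsimerman [BBT, section 1.4]).

\medskip
(B) {\it Scaling the Higgs field} (Mochizuki [Mo1, chapters 9 and 10], [Mo2]). Let $\overline U$ be a smooth projective compactification of $U$ with simple normal crossing boundary $\Delta$. An irreducible local system $L$ with quasi-unipotent local monodromy carries a tame harmonic metric. It corresponds to a stable parabolic logarithmic Higgs bundle $(H_*,\theta)$ on $(\overline U,\Delta)$ with nilpotent residues.

For $t>0$ the Higgs bundle $(H_*,t\theta)$ corresponds to an irreducible local system $L_t$ of the same kind. This construction commutes with twists by unitary characters of $\pi_1(X)$. For $t\to0$ the $L_t$ have an accumulation point $L_0$ in the character variety which, if it is irreducible, underlies a polarizable complex variation of Hodge structure.

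\medskip
(C) {\it Strictness} (Mochizuki [Mo3, chapters 5, 7 and 10]). In the situation of (B), the harmonic bundle defines a family of parabolic logarithmic $\lambda$-connections $\mathcal H_*$, for $\lambda\in\C$. At $\lambda=0$ this is the Higgs bundle, and at $\lambda=1$ it is the Deligne extension of $L$. Let $\mathcal H_{<0}\subseteq\mathcal H_0$ be the lattices whose residues at $\lambda=1$ have eigenvalues in $(0,1]$ and $[0,1)$ respectively.

Their logarithmic de Rham complexes are the de Rham complexes of the two mixed twistor $D$-modules that extend the harmonic bundle by $!$ and by $*$. So their hypercohomology groups underlie mixed twistor structures. In particular these groups are locally free in $\lambda$, and the natural map between them has constant rank. Comparing $\lambda=1$ with $\lambda=0$, the map $H^k_c(U,L)\to H^k(U,L)$ has the same rank as
\begin{equation}\label{dol}
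H^k\bigl(\overline U,(H_{<0}\otimes\Omega^\bullet(\log\Delta),\theta)\bigr)\ \longrightarrow\ H^k\bigl(\overline U,(H_{0}\otimes\Omega^\bullet(\log\Delta),\theta)\bigr)\ .
\end{equation}

\begin{Lemma}\label{scale}
Let $U$ be the complement of a divisor in $X$, and let $L$ be as in (B). Then $\chi(IC(L_t))=\chi(IC(L))$ for all $t>0$.
\end{Lemma}

{\it Proof}. The inclusion $j:U\to X$ is affine. So $IC(L)$ is the image of the morphism of perverse sheaves $j_!L[g]\to Rj_*L[g]$. Apply generic vanishing (fact 1) to its kernel, image and cokernel. This shows that $\chi(IC(L))$ is the rank of $H^g_c(U,L\otimes L_\psi)\to H^g(U,L\otimes L_\psi)$ for general $\psi$.

Unitary characters are Zariski dense, so we can choose a unitary $\psi$ which is general for both $L$ and $L_t$. The rank of (\ref{dol}) does not change if $\theta$ is replaced by $t\theta$, since multiplication by $t^i$ in degree $i$ identifies the complexes. Now apply (C) to $L\otimes L_\psi$ and to $L_t\otimes L_\psi$. \qed

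\begin{Proposition}\label{tohodge}
If $X$ carries a small perverse sheaf, then it carries a small perverse sheaf $IC(L)$ such that $L$ underlies a polarizable complex variation of Hodge structure.
\end{Proposition}

{\it Proof}. Step 1) Suppose that some small $IC(L)$ has support different from $X$. Then $L$ has rank one by lemma \ref{comp}. By (A) we can replace $L$ by a local system of finite order without changing $\chi(IC(L))$, and we are done.

So assume that all small perverse sheaves have support $X$. Choose one, $IC(L)$, whose generic rank $r$ is minimal. By lemma \ref{comp}, $L$ is defined on $U=X\setminus D$ for an irreducible divisor $D$. Let $T$ be the set of irreducible local systems $L'$ of rank $r$ on $U$ with $\chi(IC(L'))=n$, where $n=\chi(IC(L))>0$. None of them extends to $X$, so $\Lambda_D$ occurs in all the cycles $CC(IC(L'))$.

By (A) we may assume that $L$ has quasi-unipotent local monodromy. By lemma \ref{scale} all $L_t$ then lie in $T$. Hence the semisimple local system $L_0$ of (B) lies in the Zariski closure of $T$.

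\medskip
Step 2) Choose a smooth affine curve $Spec(R)$, and a map from it to the representation variety of $\pi_1(U)$, such that a general point is sent into $T$ and some point $y_0$ is sent to $L_0$. Let $L_R$ be the corresponding local system of free $R$-modules. Let $P_R$ be the image of $j_!L_R[g]\to Rj_*L_R[g]$ in the category of perverse sheaves of $R$-modules.

Since $Rj_*L_R[g]$ has no torsion, neither has $P_R$. So the derived fibers $P_y$ at the closed points $y$ are perverse. They all have the same stalkwise Euler characteristics, hence the same characteristic cycle. For general $y$ we have $P_y=IC(L_y)$ with $L_y\in T$.

Thus $\chi(P_{y_0})=n$, and $\Lambda_D$ occurs in the characteristic cycle of some constituent $P$ of $P_{y_0}$. This $P$ is small. So it has support $X$ and generic rank at least $r$. Since $P_{y_0}\vert_U=L_0[g]$ has rank $r$, the local system $L_0$ is irreducible and $P=IC(L_0)$. By (B), $L_0$ underlies a polarizable complex variation of Hodge structure. \qed

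\section{Fourier transforms}\label{fourier}

From here to the end of section \ref{div}, let $K$ be a small perverse sheaf as in proposition \ref{tohodge}. Let $Y$ be the subvariety attached to it in lemma \ref{comp}.

By Saito's theory $K$ underlies a polarizable complex Hodge module (see [Sa] and [PPS, section 2]). Let $(M,F)$ be its filtered $D$-module. Then $G=gr^FM$ is a coherent graded module over $\cO_X\otimes\Sym V$, and its support cycle on $X\times S$ is $CC(K)$. Up to a shift of the index, the graded pieces of the de Rham complex are the Koszul complexes
$$C_p\ =\ \bigl[\,G_{p-g}\otimes\textstyle\bigwedge^gV\to\cdots\to G_{p-1}\otimes V\to G_p\,\bigr]\ =\ (G\otimes^L_{\Sym V}\C)_p$$
in degrees $-g,\dots,0$. All but finitely many of them are acyclic.

Let $\alpha\in\hat X=Pic^0(X)$ correspond to the unitary character $\psi$. Then $K_\psi$ again underlies a polarizable complex Hodge module, and strictness of the direct image gives
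$$H^i(X,K_\psi)\ \cong\ \bigoplus_p H^i(X,C_p\otimes\alpha)\ .$$
Since $X$ is simple, $\cS^i(K)$ is finite for $i\neq0$. So there is an open subset $\Xo\subseteq\hat X$ with finite complement on which the Fourier--Mukai transform $\Phi(C_p)$ is a vector bundle $E_p$ in degree zero. The ranks $r_p$ of these bundles satisfy
$$\chi(K)\ =\ \sum_p r_p\ .$$

{\it Chern characters}. Write $\ch(C_p)=\sum_iy_{p,i}$ with $y_{p,i}\in H^{2i}(X,\Q)$. By the definition of $C_p$,
\begin{equation}\label{gen}
\sum_p y_{p,i}\,t^p\ =\ (1-t)^g\sum_q\ch_i(G_q)\,t^q\ .
\end{equation}
For $k<g$ we have $H^{2k}(\hat X,\Q)=H^{2k}(\Xo,\Q)$. Under this identification $\ch_k(E_p)$ is the cohomological Fourier transform of $y_{p,g-k}$.

A line bundle on $\Xo$ extends to $\hat X$. Every nonzero rational N\'eron--Severi class on a simple abelian variety is nondegenerate. So an index $p$ with $r_p\leq1$ is of one of two types:
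\begin{itemize}
\item $E_p$ is zero or a numerically trivial line bundle. Then $y_{p,i}=0$ for $1\leq i\leq g-1$.
\item $E_p$ is a nondegenerate line bundle. Then $y_{p,i}=\rho_pM_p^i/i!$ for $i\geq1$, with $\rho_p\neq0$ and $M_p\in NS(X)_\Q$. The hermitian form of $M_p$ is minus the inverse of that of $E_p$.
\end{itemize}

For $x\in X$ let $P_x\in Pic^0(\hat X)$ be the corresponding line bundle. A {\it homogeneous} bundle on $\hat X$ is an iterated extension of such line bundles.

\begin{Lemma}\label{filt}
Let $\xi\in S$ be general. Let $z$ be a critical point of $\xi$ on $Y$, viewed locally as a function of $\xi$. There is a vector bundle $\cE$ on $\Xo$, with a finite increasing filtration by subbundles $\cF_p$ such that $\cF_p/\cF_{p-1}\cong E_p$, which has the following properties.
\begin{enumerate}
\item $\cE$ is the restriction of a homogeneous bundle, and $P_z$ is a direct summand of $\cE$.
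\item For each $v\in S$ there is an operator $\kappa_v$ of degree one on $H^\bullet(\Xo,\cE\otimes P_z^{-1})$. It maps the image of $H^i(\Xo,\cF_p\otimes P_z^{-1})$ into the image of $H^{i+1}(\Xo,\cF_{p-1}\otimes P_z^{-1})$. On the summand $H^\bullet(\Xo,\cO)$ it acts as the cup product with $dz(v)\in V=H^1(\hat X,\cO)$.
\end{enumerate}
\end{Lemma}

{\it Proof}. On $\Xo$ the transform $\Phi(G)$ is a bounded complex of coherent graded $\cO\otimes\Sym V$-modules, and $\Phi(G)\otimes^L_{\Sym V}\C=\bigoplus_pE_p$. Locally on $\Xo$, lift bases of the $E_p$. This gives a map from a free graded module to $\Phi(G)$, whose cone vanishes by the graded Nakayama lemma. Hence $\Phi(G)$ is a vector bundle on $\Xo\times S$.

The submodules generated in degrees $\leq p$ filter this bundle, and the graded quotients are the pullbacks of the $E_p$. Let $(\cE,\cF_p)$ be the restriction of this filtered bundle to $\Xo\times\{\xi\}$.

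Near a general $\xi$ the sheaf $G$ is finite and flat over $S$. So $\cE$ is the transform of a sheaf of finite length, and is homogeneous. Since $\Lambda_Y$ has multiplicity one, $G$ is a line bundle on the graph of $z$ near $(z,\xi)$. Over a formal neighborhood of $\xi$ the family $\Phi(G)$ therefore has the direct summand $P_{z(\xi')}$. This proves 1.

Let $\kappa_v$ be the connecting homomorphism of the first order deformation of $\cE$ in the direction $v$, tensored with the fixed line bundle $P_z^{-1}$. The filtration extends to this deformation, and the induced deformations of the $E_p$ are trivial. Hence $\kappa_v$ lowers the filtration. The summand $P_z$ deforms as the Poincar\'e bundle along $z(\xi')$, which has Kodaira--Spencer class $dz(v)$. \qed

\section{Supports of codimension at least two}\label{codim}

In this section suppose $d=\dim Y\leq g-2$. Then $Y$ is the support of $K$, and $K$ has generic rank one.

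Let $\Omega$ be the translation invariant $(d,d)$-form on $\hat X$ which represents the Fourier transform of $[Y]$. The tangent space of $\hat X$ is $H^1(X,\cO)=\overline S$. Consider the complex $d$-plane spanned by $\overline\eta_1,\dots,\overline\eta_d$. On it $\Omega$ takes the value
$$c\cdot\int_Y i^{d^2}\,\eta\wedge\overline\eta\ ,\qquad \eta=\eta_1\wedge\dots\wedge\eta_d\ ,$$
where $c\neq0$ is independent of the $\eta_j$.

By a theorem of Ran [R, section II], a nonzero decomposable $d$-form on a simple abelian variety does not vanish identically on any subvariety of dimension $d$. So, after a change of sign if necessary, $\Omega$ is positive on all complex $d$-planes. Fix an invariant K\"ahler form $\omega$ on $\hat X$. By compactness of the Grassmannian there is an $\varepsilon>0$ such that $\Omega-\varepsilon\omega^d$ is nonnegative on all complex $d$-planes. Hence
\begin{equation}\label{pos}
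\gamma\cdot\Omega\cdot\omega^{k-d}\ \geq\ \varepsilon\,\gamma\cdot\omega^k
\end{equation}
for every class $\gamma$ which is a limit of effective $\Q$-cycles of dimension $k\geq d$.

The next lemma plays the role of the inequality $\chi(\omega_Y)\geq g-d$ in [PP]. Chern classes are used for a similar purpose in [LP].

\begin{Lemma}\label{rank}
Let $Q$ be a vector bundle on $\Xo$ which is a quotient of the restriction of a homogeneous bundle. Suppose $\ch_d(Q)=\pm\Omega$ and $\ch_k(Q)=0$ for $d<k<g$. Then $Q$ has rank at least $g-d$.
\end{Lemma}

{\it Proof}. Let $H$ be the third power of an ample line bundle on $\hat X$. The tensor product of $H$ with any homogeneous bundle is globally generated. So for every $N\geq1$ the bundle $[N]^*Q\otimes H$ is globally generated on $[N]^{-1}(\Xo)$, and its Chern classes are represented by effective cycles. Since $[N]^*$ acts on $H^{2s}$ as $N^{2s}$, the class
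$$c_s(Q)\ =\ \lim_{N\to\infty}N^{-2s}\,c_s([N]^*Q\otimes H)$$
is a limit of effective $\Q$-cycles for every $s<g$.

Let $s<g$ be maximal with $c_s(Q)\neq0$. Then $s\leq rank(Q)$ and $c_s(Q)\cdot\omega^{g-s}>0$. Suppose $s+d<g$. Newton's identity in degree $s+d$ reads
$$(s+d)\,c_{s+d}\ =\ \sum_{k=1}^{s+d}(-1)^{k-1}\,k!\ \ch_k\cdot c_{s+d-k}\ .$$
The left side and the terms with $k<d$ vanish by the choice of $s$. The terms with $k>d$ vanish by assumption. So $c_s(Q)\cdot\Omega=0$, which contradicts (\ref{pos}). Hence $s\geq g-d$. \qed

\begin{Proposition}\label{high}
The case $\dim Y\leq g-2$ does not occur.
\end{Proposition}

{\it Proof}. Normalize the index so that, at a general point of $Y$, the piece $G_q$ is the $q$-th symmetric power of the normal bundle, up to a line bundle. All $G_q$ are supported on $Y$. So (\ref{gen}) gives $y_{p,i}=0$ for $i<g-d$, and
$$\sum_p y_{p,g-d}\,t^p\ =\ (1-t)^d\cdot[Y]\ .$$
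Thus $\ch_k(E_p)=0$ for $d<k<g$, and $\ch_d(E_p)=\pm\binom dp\,\Omega$.

Lemma \ref{rank} now applies to the bundles $\cF_0^\vee$ and $\cE/\cF_{d-1}$ from lemma \ref{filt}. So both have rank at least $g-d$.

For $0<p<d$ we have $\ch_d(E_p)\neq0$ and $\ch_{g-1}(E_p)=0$. This excludes both types with $r_p\leq1$, so $r_p\geq2$. Altogether
$$\chi(K)\ \geq\ 2(g-d)+2(d-1)\ =\ 2g-2\ ,$$
and $K$ is not small. \qed

\section{Divisors}\label{div}

Now $Y=D$ is a divisor, and $K$ has support $D$ or $X$. The divisor $D$ is ample, since $X$ is simple. For a polynomial $\varphi\in\Q[p]$ put
$$T_i(\varphi)\ =\ \sum_p\varphi(p)\,y_{p,i}\ .$$

\begin{Lemma}\label{moment}
\begin{enumerate}
\item For $i\geq1$ and $\deg\varphi<g-i$ we have $T_i(\varphi)=0$.
\item For $\deg\varphi\leq g$ the class $T_1(\varphi)$ is a multiple of $[D]$. It is nonzero if $\deg\varphi=g-1$.
\end{enumerate}
\end{Lemma}

{\it Proof}. The graded module $G$ defines a coherent sheaf $\tilde G$ on $X\times\mathbb P^{g-1}$ whose support has dimension $g-1$. For large $q$ the sheaf $G_q$ is the derived direct image of $\tilde G(q)$. By Grothendieck--Riemann--Roch, $\ch_i(G_q)$ is therefore a polynomial in $q$ of degree at most $i-1$ for large $q$. For $i=1$ it is the constant $[D]$, since $\Lambda_D$ has multiplicity one and no other divisor occurs in $CC(K)$.

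So the Laurent polynomial (\ref{gen}) is divisible by $(1-t)^{g-i}$. For $i=1$ the quotient takes the value $[D]$ at $t=1$. Applying $\varphi(t\frac{d}{dt})$ and putting $t=1$ gives assertion 1 and the nonvanishing in 2.

On $X\setminus D$ the $D$-module $M$ is zero or a flat vector bundle, and there it coincides with $F_qM$ for large $q$. The kernel of $H^2(X,\Q)\to H^2(X\setminus D,\Q)$ is spanned by $[D]$. So $c_1(F_qM)\in\Q\cdot[D]$ for large $q$. Therefore
$$\sum_py_{p,1}\,t^p\ =\ (1-t)^{g+1}\sum_qc_1(F_qM)\,t^q$$
is divisible by $(1-t)^{g+1}$ modulo $\Q\cdot[D]$. This proves 2. \qed

\medskip
Steps 1 and 2 of the next proof are a version, for matrices, of the classical argument which shows that few points with the Cayley--Bacharach property must be collinear (see [EGH]).

\begin{Lemma}\label{definite}
If $E_p$ is a nondegenerate line bundle, then it is ample or anti-ample.
\end{Lemma}

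{\it Proof}. Let $I$ be the set of indices $p$ for which $E_p$ is a nondegenerate line bundle, and assume $I\neq\emptyset$. Let $J$ be the set of indices with $r_p\geq2$, and put $k=g-1-\#J$. From $\#I+2\,\#J\leq\chi(K)\leq2g-3$ we get
$$1\ \leq\ \#I\ \leq\ 2k-1\ .$$
Put $\pi(p)=\prod_{a\in J}(p-a)$, and $w_p=\pi(p)\rho_p\neq0$ for $p\in I$. Lemma \ref{moment}, applied to $\varphi=\pi(p)p^j$, gives
\begin{equation}\label{cb}
\sum_{p\in I}w_p\,p^j\,M_p^i\ =\ 0\qquad\mbox{ for }\ i\geq1,\ j\geq0,\ i+j\leq k\ .
\end{equation}
We view elements of $NS(X)_\Q$ as linear maps $V\to\overline V^*$, that is, as $g\times g$ matrices. The nonzero ones are invertible. Up to constants, the coefficients of the form $M_p^i$ are the $i\times i$ minors of $M_p$.

Consider the points $x_p=(p,M_p)$ in $\Q\times NS(X)_\Q$, for $p\in I$. By a {\it line} we mean the graph of an affine linear map $\ell:\Q\to NS(X)_\Q$.

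\medskip
Step 1) Fix $p_0\in I$. We claim that there are no $k-1$ lines $\ell_1,\dots,\ell_{k-1}$ which avoid $x_{p_0}$ and cover all the other points $x_p$.

Suppose that such lines exist, and put $\ell_0=0$. The $k$ matrices $M_{p_0}-\ell_j(p_0)$ are invertible, and $k\leq g$. So we can choose $v_0,\dots,v_{k-1}\in V$ such that
$$\Psi(p,N)\ =\ \bigwedge_{j=0}^{k-1}\ \bigl(N-\ell_j(p)\bigr)v_j$$
does not vanish at $x_{p_0}$. It vanishes at all the other $x_p$.

On the other hand, the coordinates of $\Psi$ are linear combinations of products of $p^j$ with $i\times i$ minors of $N$, where $i\geq1$ and $i+j\leq k$. So (\ref{cb}) implies $\sum_pw_p\Psi(x_p)=0$. This contradiction proves the claim. In particular $k\geq2$.

\medskip
Step 2) Divide the points other than $x_{p_0}$ into classes, according to the line which joins them to $x_{p_0}$. There are at most $2k-2$ of these points.

Suppose that every class has at most $k-1$ elements. List the points class by class, and pair the $j$-th point with the $(j+k-1)$-th whenever the latter exists. The two points of a pair belong to different classes, so the line through them avoids $x_{p_0}$. An unpaired point also lies on some line avoiding $x_{p_0}$. We have used at most $k-1$ lines, which contradicts step 1.

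Hence every $x_p$ lies on a line containing at least $k+1$ of the points. Two different such lines would contain at least $2k+1$ points. So all the points lie on one line:
$$M_p\ =\ N_0+pN_1\qquad\mbox{ for all }p\in I\ .$$

\medskip
Step 3) Put $\mu_j=\sum_{p\in I}w_pp^j$. Then
$$T_1(\pi(p)p^j)\ =\ \mu_jN_0+\mu_{j+1}N_1\ .$$
By lemma \ref{moment} this class is zero for $j=k-1$, a nonzero multiple of $[D]$ for $j=k$, and a multiple of $[D]$ for $j=k+1$.

Suppose that $N_0$ and $N_1$ are linearly independent. The first relation gives $\mu_k=0$. The second then gives $\mu_{k+1}\neq0$ and $N_1\in\Q\cdot[D]$. The third gives $N_0\in\Q\cdot[D]$, a contradiction.

So $N_0$ and $N_1$ span a space of dimension one, which contains $[D]$ by the second relation. Thus all $M_p$ are multiples of the ample class $[D]$. They are definite, and so are the hermitian forms of the $E_p$. \qed

\begin{Proposition}\label{low}
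The case $\dim Y=g-1$ does not occur.
\end{Proposition}

{\it Proof}. Take $\xi$ and $z$ as in lemma \ref{filt}. Then $z$ is a general point of $D$, so we may assume that no $E_p$ is isomorphic to $P_z$.

The restriction map from $H^i(\hat X,\cdot)$ to $H^i(\Xo,\cdot)$, for a line bundle, is bijective for $i\leq g-2$ and injective for $i=g-1$. Ample, anti-ample and nontrivial flat line bundles on $\hat X$ have no cohomology in the degrees $1,\dots,g-1$. So lemma \ref{definite} implies
\begin{equation}\label{van}
H^i(\Xo,E_p\otimes P_z^{-1})=0\qquad\mbox{ if }\ r_p\leq1\ \mbox{ and }\ 1\leq i\leq g-2\ .
\end{equation}

The differential $dz:S\to V$ has image $T_zD$. Choose $v_1,\dots,v_{g-1}\in S$ such that the $dz(v_j)$ are linearly independent. Let $\gamma_0\in H^0(\Xo,\cE\otimes P_z^{-1})$ be the inclusion of the summand $P_z$, and put $\gamma_i=\kappa_{v_i}(\gamma_{i-1})$. Then
$$\gamma_i\ =\ \pm\,dz(v_1)\wedge\dots\wedge dz(v_i)\ \in\ \textstyle\bigwedge^iV\ \subseteq\ H^i(\Xo,\cO)$$
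is nonzero for $0\leq i\leq g-1$.

Let $p_i$ be the smallest index $p$ such that $\gamma_i$ comes from $H^i(\Xo,\cF_p\otimes P_z^{-1})$. By minimality $H^i(\Xo,E_{p_i}\otimes P_z^{-1})\neq0$, and by lemma \ref{filt}
$$p_0>p_1>\dots>p_{g-1}\ .$$
So these $g$ pieces $E_{p_i}$ are distinct and nonzero. By (\ref{van}), those with $1\leq i\leq g-2$ have rank at least two. Hence $\chi(K)\geq2(g-2)+2=2g-2$, and $K$ is not small. \qed

\section{Proof of the main theorems}

{\it Proof of theorem \ref{simple}}. On a simple abelian variety the irreducible translation invariant perverse sheaves are the $L_\psi[g]$, by fact 4 of section \ref{direct}. For $g=1$ there is nothing to prove, and for $g=2$ the assertion follows from lemma \ref{comp}. For $g\geq3$ there is no small perverse sheaf, by propositions \ref{tohodge}, \ref{high} and \ref{low}. \qed

\medskip
{\it Proof of theorem \ref{main}}. After a translation we may replace $X$ by $\langle Z\rangle$. Suppose that $K$ is not translation invariant. Then $\chi(K)\geq1$ by [We].

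\medskip
Step 1) Let $f:X\to B$ be a simple quotient. The image $f(Z)$ generates $B$, so it is not a point. By lemma \ref{push}, $K_B$ therefore has a constituent which is neither a skyscraper sheaf nor translation invariant. Theorem \ref{simple} gives $\chi(K)=\chi(K_B)\geq2\dim B-2$. Every simple factor of $X$ occurs as a quotient, so $\chi(K)\geq2b-2$.

\medskip
Step 2) Let $W_1,\dots,W_s$ be the nondegenerate subvarieties whose conormal varieties occur in $CC(K)$. Put $X_1=\langle W_1\rangle+\dots+\langle W_s\rangle$. By (\ref{index}) and proposition \ref{gd},
$$\chi(K)\ \geq\ \sum_j\gd(W_j)\ \geq\ \dim X_1\ .$$

Let $B$ be a simple quotient of $X/X_1$. All $W_j$ map to points of $B$. So by lemma \ref{cc}, every nondegenerate subvariety which occurs in $CC(K_B)$ is a point. Applying lemma \ref{comp} to the constituent found in step 1, we get $\dim B=1$. Thus all simple factors of $X/X_1$ are elliptic curves.

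\medskip
Step 3) Let $A=Stab(Z)^0$ and $f:X\to B=X/A$. The subvariety $f(Z)$ is nondegenerate, and it is the support of $K_B$ by lemma \ref{push}. So lemma \ref{cc} gives $f(Z)\subseteq f(W_j)$ for some $j$. Since $f(Z)$ generates $B$, this implies $X_1+A=X$.

Hence $X/X_1$ is a quotient of $A$ whose simple factors are all elliptic, and $\dim X/X_1\leq e$. By step 2, $\chi(K)\geq g-e$. \qed

\bigskip\noindent
{\bf References}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{\medskipamount}

[BBT] Bakker B., Brunebarbe Y., Tsimerman J., {\it The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms}, arXiv:2408.16441

[BBD] Beilinson A., Bernstein J., Deligne P., {\it Faisceaux pervers}, Ast\'erisque 100 (1982)

[BW] Budur N., Wang B., {\it Absolute sets and the Decomposition Theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), arXiv:1702.06267

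[EGH] Eisenbud D., Green M., Harris J., {\it Cayley--Bacharach theorems and conjectures}, Bull. Amer. Math. Soc. 33 (1996)

[FK] Franecki J., Kapranov M., {\it The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000)

[JKLM] Javanpeykar A., Kr\"amer T., Lehn C., Maculan M., {\it The monodromy of families of subvarieties on abelian varieties}, arXiv:2210.05166

[KrW] Kr\"amer T., Weissauer R., {\it Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015), arXiv:1111.4947

[LP] Lazarsfeld R., Popa M., {\it Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds}, Invent. Math. 182 (2010)

[LMW] Liu Y., Maxim L., Wang B., {\it Perverse sheaves on semi-abelian varieties}, arXiv:1804.05014

[Mo1] Mochizuki T., {\it Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006)

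[Mo2] Mochizuki T., {\it Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II}, Mem. Amer. Math. Soc. 185 (2007)

[Mo3] Mochizuki T., {\it Mixed twistor $D$-modules}, Lecture Notes in Mathematics 2125, Springer (2015)

[PP] Pareschi G., Popa M., {\it Strong generic vanishing and a higher-dimensional Castelnuovo--de Franchis inequality}, Duke Math. J. 150 (2009)

[PPS] Pareschi G., Popa M., Schnell C., {\it Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds}, Geom. Topol. 21 (2017), arXiv:1505.00635

[PS] Popa M., Schnell C., {\it Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma 1 (2013)

[R] Ran Z., {\it On subvarieties of abelian varieties}, Invent. Math. 62 (1981)

[Sa] Saito M., {\it Modules de Hodge polarisables}, Publ. RIMS 24 (1988); {\it Mixed Hodge modules}, Publ. RIMS 26 (1990)

[S] Schnell C., {\it Holonomic $D$-modules on abelian varieties}, Publ. Math. IH\'ES 121 (2015), arXiv:1307.1937

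[V] Voisin C., {\it Chow rings and gonality of general abelian varieties}, Ann. H. Lebesgue 1 (2018); numbering as in arXiv:1802.07153

[We] Weissauer R., {\it Degenerate perverse sheaves on abelian varieties}, arXiv:1204.2247

[W1] Weissauer R., {\it On subvarieties of abelian varieties with degenerate Gau\ss\ mapping}, arXiv:1110.0095

[W2] Weissauer R., {\it Vanishing theorems for abelian varieties over finite fields}, arXiv:1407.0844

\endgroup

\end{document}
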